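\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\M{\mathcal{M}}
\newcommand\Sc{\mathcal{S}}
\newcommand\eps{\varepsilon}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Rm{\operatorname{Rm}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ang[1]{\langle #1\rangle}

\begin{document}

\title{Riesz transforms, scalar curvature and the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{42B20 (primary), 53E20, 58J35 (secondary).}
\keywords{Riesz transform, scalar curvature, Ricci flow, dimension-free estimates, non-doubling spaces}

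\begin{abstract}
We obtain $L^p$ bounds for the Riesz transform, for arbitrarily large $p$ and in every dimension, with scalar curvature in place of Ricci curvature. Given $p\in(1,\infty)$, we show that the Riesz transform is bounded on $L^p$ on every complete manifold of nonnegative scalar curvature whose isoperimetric constant, or Perelman entropy, is close enough to the Euclidean one. Such manifolds need not be doubling, and the required closeness must depend on $p$. This is deduced from a dimension-free theorem: if the scalar curvature of a Ricci flow lies between $0$ and $\eps_p/t$ for all $t>0$, then the Riesz transform of the initial metric has $L^p$ norm at most $C_p$, where $\eps_p$ and $C_p$ depend on $p$ alone. A local version gives uniform bounds, for every $p\in(1,\infty)$, along Ricci flows with bounded scalar curvature, collapsed or not.
\end{abstract}

\maketitle

\section{Introduction}

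Let $\M$ be a complete connected Riemannian manifold of dimension $n$, with Riemannian measure $\mu$ and positive Laplacian $\Delta=d^*d$. In 1983 Strichartz \cite{Str} asked for which $\M$ and which $p$ the Riesz transform
$$
d\Delta^{-1/2}\colon L^p(\M)\to L^p(\M;T^*\M)
$$
is bounded. Boundedness for $p$ and for the dual exponent $p'$ identifies the Sobolev space defined by the gradient with the one defined by $\Delta^{1/2}$.

The classical tools for this problem need the doubling condition
\begin{equation}\label{doub}
\mu(B(x,2r))\le C\mu(B(x,r)),\qquad x\in\M,\ r>0.
\end{equation}
Hassell and Sikora \cite{HS}, building on \cite{CCH,Ca}, found the exact range of $p$ on a class of connected sums for which \eqref{doub} fails. They pointed to Stein's dimension-free bound on $\R^n$ \cite{St2} as a sign that doubling should be inessential. For $p\le2$ this is now settled: Chen, Jiang, Li and Li \cite{CJLL} proved the conjecture of Coulhon and Duong that the Riesz transform is bounded for $1<p\le2$ on every complete manifold.

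For $p>2$ boundedness can fail \cite{CD}, and one wants to know which features of the geometry produce it. The model result is Bakry's theorem \cite{Ba}: if $\Ric\ge0$, then the Riesz transform is bounded for all $1<p<\infty$, with a norm depending only on $p$. Later curvature criteria allow some negative Ricci curvature, provided that it is controlled in an integral or spectral sense; see for example \cite{CDS,MMPV} and the references there. There are also criteria in terms of the gradient of the heat semigroup. That of Auscher, Coulhon, Duong and Hofmann \cite{ACDH} assumes \eqref{doub} and a Poincar\'e inequality. Very recently Chen, Duong, Li and Yan \cite{CDLY} showed that the pointwise estimate
\begin{equation}\label{BE}
|de^{-t\Delta}f|^2\le Ce^{-t\Delta}|df|^2
\end{equation}
alone gives boundedness for all $p\in(2,\infty)$.

Here we assume nothing about the Ricci tensor beyond a lower bound on its trace, the scalar curvature $R$. We combine this with the almost Euclidean isoperimetric inequality
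\begin{equation}\label{iso}
\operatorname{Area}(\partial\Omega)^n\ge(1-\delta)\,n^n\omega_n\,\mu(\Omega)^{n-1}
\end{equation}
for all bounded smooth domains $\Omega$, where $\omega_n$ is the volume of the Euclidean unit ball. Alternatively we use Perelman's entropy condition \cite{Pe}
\begin{equation}\label{ent}
\int_\M\Big(\tau\big(4|d\varphi|^2+R\varphi^2\big)-\varphi^2\log\varphi^2\Big)d\mu-\frac n2\log(4\pi\tau)-n\ge-\delta
\end{equation}
for all $\tau>0$ and all $\varphi\in C_c^\infty(\M)$ with $\|\varphi\|_2=1$. Our first main result is the following.

\begin{theorem}\label{thm:main}
For every $n\ge3$ and $1<p<\infty$ there is $\delta=\delta(n,p)>0$ with the following property. Let $\M$ be a complete $n$-manifold with $R\ge0$ which satisfies either \eqref{iso} or \eqref{ent}. Then the Riesz transform $d\Delta^{-1/2}$ and the Hodge projection $d\Delta^{-1}d^*$ are bounded on $L^p$, and
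$$
C_p^{-1}\|\Delta^{1/2}f\|_p\le\|df\|_p\le C_p\|\Delta^{1/2}f\|_p,\qquad f\in C_c^\infty(\M).
$$
The constant $C_p$ and the bounds on the two operators depend only on $p$.
\end{theorem}

These manifolds can be far from Euclidean as metric spaces. In Section~\ref{sec:ex} we show that for every $n\ge4$ and every $\delta>0$ the class contains a manifold which is not doubling. It also contains a manifold whose Riesz transform is unbounded for large $p$. So $\delta$ must depend on $p$, and neither the hypotheses of \cite{ACDH} nor \eqref{BE} hold throughout the class.

Theorem~\ref{thm:main} is a consequence of a result in which the dimension and the volume play no role.

\begin{definition}\label{def:RF}
By a \emph{Ricci flow} on $[0,T]$ we mean a family of complete metrics $g_t$, smooth on $\M\times[0,T]$, which satisfies $\partial_tg_t=-2\Ric$ and has bounded curvature on $\M\times[t_0,T]$ for each $t_0>0$. We write $\Delta_t$ for the Laplacian of $g_t$.
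\end{definition}

\begin{theorem}\label{thm:flow}
For every $1<p<\infty$ there are $\eps_p>0$ and $C_p<\infty$, depending only on $p$, with the following property. If the scalar curvature of a Ricci flow on $[0,T]$ satisfies
\begin{equation}\label{Rbound}
-\frac{\eps_p}{T}\le R\le\frac{\eps_p}{t}\qquad\text{on }\M\times(0,T],
\end{equation}
then, with respect to the initial metric $g_0$,
\begin{equation}\label{local}
\big\|d(T^{-1}+\Delta_0)^{-1/2}\big\|_{p\to p}\le C_p.
\end{equation}
If such flows start from $g_0$ for arbitrarily large $T$, then $\|d\Delta_0^{-1/2}\|_{p\to p}\le C_p$.
\end{theorem}

Any bound $|R|\le A$ implies \eqref{Rbound} on a time interval of length $\eps_p/A$. For flows with bounded scalar curvature we therefore get local estimates for all $p$ with no smallness assumption. In particular this applies along collapsing K\"ahler--Ricci flows; see Section~\ref{sec:gen}.

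Let us compare these theorems with the work of Lee, Naber and Neumayer \cite{LNN}, which is the closest on the geometric side. Under small lower bounds on scalar curvature and entropy, they showed that the distance function can degenerate completely. They also constructed charts in which the metric is $L^p$-close to the Euclidean one. These charts compare Sobolev norms with a loss in the exponent, and have been used to improve the integrability of gradients in \cite[Section~7]{MY}. Heat kernel bounds for noncollapsed flows with bounded scalar curvature are due to Bamler and Zhang \cite{BZ}. As in \cite{LNN,BZ}, the evolution equation of $R$ is our source of information on the Ricci tensor. We use no charts, balls or kernel bounds, which is why the constants in Theorem~\ref{thm:flow} see neither dimension nor collapsing.

The idea of the proof is as follows. Bakry's argument rests on the fact that $|du|$ is a subsolution when $u$ solves the heat equation. For the heat equation coupled to the Ricci flow this holds with no curvature assumption. That equation therefore provides a good Littlewood--Paley decomposition of $1$-forms, and the problem is to relate it to the spectral decomposition of the fixed operator $\Delta_0$. We do so by evolving $dv$ in two ways: as a $1$-form, which commutes with $d$, and as a vector density, which commutes with $d^*$. The two evolutions differ by a term of order zero, which is controlled by a supersolution built from $\sqrt{tR}$. This gives uniform $L^p$ bounds for the interaction of the two decompositions (Section~\ref{sec:grad}) and decay in $L^2$ (Section~\ref{sec:orth}). We then interpolate, in the manner of \cite{DR}. The bilinear estimate in Section~\ref{sec:heat} uses a smooth variant of the Bellman function of Nazarov and Treil \cite{NT}, which was applied to Bakry's theorem in \cite{CaD}.

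\section{Preliminaries}

\subsection{Evolving metrics}\label{sec:evol}
Call a smooth family $(g_t)_{0\le t\le T}$ of complete metrics \emph{regular} if its curvature tensor and $\partial_tg_t$ are bounded, together with all their covariant derivatives in space and time. These bounds only serve to justify computations, and never enter our constants. Functions and forms are real unless we interpolate. We write $\Delta=\Delta_t$ for the Hodge Laplacian of $g_t$ on functions and on $1$-forms, and put
$$
\Box=\partial_t+\Delta_t,\qquad H=\tfrac12\tr\partial_tg_t,\qquad E=H\operatorname{Id}-\partial_tg_t,
$$
where symmetric tensors are viewed as endomorphisms. Norms at time $t$ refer to $g_t$ and its measure $\mu_t$. Since $\partial_t\mu_t=H\mu_t$, we have for $1$-forms
\begin{equation}\label{pair}
\frac d{dt}\int\ang{\alpha,\eta}\,d\mu_t=\int\big(\ang{\partial_t\alpha,\eta}+\ang{\alpha,\partial_t\eta}+\ang{E\alpha,\eta}\big)d\mu_t.
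\end{equation}

The metrics of a regular family are uniformly equivalent and have at most exponential volume growth. There is a smooth function $\varrho$, comparable to one plus the distance from a fixed point, with bounded gradient and Hessian \cite{Ta}. Let $\Sc$ be the class of smooth functions and forms all of whose covariant derivatives are $O(e^{-A\varrho})$ for every $A$, uniformly in $t$ if they depend on $t$. Integration by parts is valid in $\Sc$.

If $B$ is an endomorphism field, bounded with all its derivatives, then $\Box\alpha+B\alpha=0$ has a unique solution in $\Sc$ for each initial value in $\Sc$. This is standard. The bounded solution decays by the maximum principle with barriers $e^{Ct-A\varrho}$, and its derivatives decay by local parabolic estimates in exponential coordinates.

\begin{lemma}\label{lem:int}
Let $\Phi$ be continuous on $\M\times[0,\tau]$, smooth for $t>0$, and dominated by an integrable function independent of $t$. Suppose that $\Box\Phi\le G_1-G_2$, where $G_1,G_2\ge0$ and $G_1$ is integrable. Then
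$$
\int\Phi\,d\mu_\tau+\int_0^\tau\!\!\int G_2\,d\mu_t\,dt\le\int\Phi\,d\mu_0+\int_0^\tau\!\!\int\big(G_1+|H\Phi|\big)d\mu_t\,dt.
$$
\end{lemma}

\begin{proof}
Take cutoffs $\chi_i=\chi(\varrho/i)$ increasing to $1$. Then $\Delta_t\chi_i\to0$ uniformly, and
$$
\frac d{dt}\int\chi_i\Phi\,d\mu_t=\int\big(\chi_i(\Box\Phi+H\Phi)-\Phi\,\Delta_t\chi_i\big)d\mu_t.
$$
Integrate in $t$ and let $i\to\infty$.
\end{proof}

\subsection{Square functions}
Let $L=1+\Delta_0$ and $1<p<\infty$. The general theory of symmetric contraction semigroups \cite{St1,Co} gives, for $j=1,2$,
\begin{equation}\label{stein}
\Big\|\Big(\int_0^\infty|(sL)^je^{-sL}f|^2\frac{ds}s\Big)^{1/2}\Big\|_p\le C_p\|f\|_p,\qquad
\|(s\Delta_0)^je^{-s\Delta_0}\|_{p\to p}\le C_p,
\end{equation}
with constants depending only on $p$. This is all that we need to know about the semigroup of the fixed metric.

\subsection{Existence of the Ricci flow}
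We use the following form of Perelman's pseudolocality theorem, due to Cheng. It needs no bound on the initial curvature.

\begin{proposition}[\cite{Cheng}]\label{prop:exist}
For every $n$ and $\alpha>0$ there is $\delta>0$ with the following property. Let $(\M,g_0)$ be a complete $n$-manifold with $R\ge0$ satisfying \eqref{iso} or \eqref{ent}. Then for every $T$ there is a Ricci flow on $[0,T]$ starting from $g_0$, with $|\Rm|\le\alpha/t$ and $R\ge0$.
\end{proposition}

\begin{proof}
Under \eqref{iso}, a complete flow with $|\Rm|\le\alpha/t$ is given by \cite[Theorem~1.4]{Cheng}, applied with a large radius.

Under \eqref{ent}, \cite[Theorem~1.2]{Cheng} gives for every $r$ a smooth flow on $B(o,r)\times[0,cr^2]$ starting from $g_0$, with $|\Rm|\le\alpha/t$ and $c=c(n,\alpha)$. By \cite[Theorem~3.1]{Chen} and Shi's derivative estimates, these flows are bounded in $C^\infty$ on compact subsets of $\M\times[0,\infty)$. So a subsequence converges as $r\to\infty$. The limit is complete by the shrinking balls lemma \cite[Theorem~2.4]{Cheng}.

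Finally, nonpositive lower bounds for $R$ are preserved by every complete flow \cite[Corollary~2.3]{Chen}.
\end{proof}

\subsection{A key lemma}
The Ricci flow equation enters the proof only through the following property.

\begin{definition}\label{def:contr}
Let $\kappa>0$. A regular family is \emph{$\kappa$-controlled} if there are bounded continuous functions $W,\beta$ on $\M\times[0,T]$, with $\beta$ smooth for $t>0$, such that
\begin{gather}
-Wg_t\le\partial_tg_t\le Wg_t,\qquad |H|\le W,\qquad \Ric\ge-Wg_t,\label{W}\\
0\le\beta\le\kappa,\qquad \Box\beta\ge W+\frac{\beta}{8t}.\label{beta}
\end{gather}
\end{definition}

This property is preserved by restriction to $[0,s]$ and by the parabolic rescaling $g_t\mapsto s^{-1}g_{st}$.

\begin{lemma}\label{lem:key}
Let $0<\eps\le1/48$. A regular Ricci flow on $[0,T]$ with $-\eps/T\le R\le\eps/t$ is $4\sqrt\eps$-controlled.
\end{lemma}

\begin{proof}
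The function $W=2|\Ric|+|R|$ satisfies \eqref{W}. Put $y=\big(t(R+2\eps/T)\big)^{1/2}$. For $t>0$ we have $0<y\le\sqrt{3\eps}\le1/4$, and so $|R|\le y^2/t\le y/4t$. Hamilton's equation $\Box R=2|\Ric|^2$ gives
$$
\Box y\ge\frac{\Box(y^2)}{2y}=\frac{t|\Ric|^2}{y}+\frac y{2t}\ge|\Ric|+\frac y{4t}.
$$
Hence $\beta=2y$ satisfies $\Box\beta\ge2|\Ric|+y/4t+\beta/8t\ge W+\beta/8t$.
\end{proof}

\section{Heat equations along the flow}\label{sec:heat}

In Sections~\ref{sec:heat}--\ref{sec:orth} we fix $P\ge2$ and put $\theta=1/(50P)$. We consider a $\kappa$-controlled family on $[0,1]$ with $\kappa\le\theta^2/16$. \emph{Constants $C$ and $c$ depend only on $P$.} We write $\iint$ for $\int_0^1\int_\M\cdots\,d\mu_t\,dt$. Put $b=\beta/\kappa$ and $U=W/\kappa$, so that
\begin{equation}\label{b}
0\le b\le1,\qquad \Box b\ge U+\frac b{8t},\qquad |H|\le\kappa U,\qquad |E\alpha|\le2\kappa U|\alpha|.
\end{equation}

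A \emph{field} is a finite family $\alpha=(\alpha^k)$ of time-dependent functions or $1$-forms in $\Sc$, each with a number $\lambda_k\ge0$ attached to it. We put $|\alpha|^2=\sum|\alpha^k|^2$ and
$$
\Gamma(\alpha)^2=\sum_k\Big(|\nabla\alpha^k|^2+\lambda_k^2|\alpha^k|^2+(\Ric+Wg_t)(\alpha^k,\alpha^k)\Big),
$$
where the last term is omitted for functions. All the terms are nonnegative. We denote the associated bilinear expression by $\Gamma(\alpha,\eta)$. The field is \emph{admissible} if $F^k=(\Box+\lambda_k^2)\alpha^k$ satisfies
$$
|F|\le\theta U|\alpha|.
$$
For a single $1$-form, the Bochner formula $\Delta=\nabla^*\nabla+\Ric$ gives
$$
\Box|\alpha|^2+2\Gamma(\alpha)^2=2\ang{F,\alpha}+2W|\alpha|^2-\partial_tg_t(\alpha,\alpha).
$$
For a function the last two terms are absent. Every field therefore satisfies
\begin{equation}\label{boch}
\big|\Box|\alpha|^2+2\Gamma(\alpha)^2\big|\le2|F||\alpha|+3W|\alpha|^2,
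\end{equation}
and for an admissible field the right side is at most $4\theta U|\alpha|^2$.

In the next three proofs we may assume that the fields vanish nowhere for $t>0$. Indeed, we can append a component $\eps\varphi$, where $\varphi\in\Sc$ solves $\Box\varphi=0$ and is positive for $t>0$, and let $\eps\to0$ at the end. Then $r=|\alpha|$ is smooth for $t>0$, and $|dr|\le\Gamma(\alpha)$. For $\ell\ge1$ we have $\Box r^\ell=\frac\ell2r^{\ell-2}\Box r^2-\ell(\ell-2)r^{\ell-2}|dr|^2$. So an admissible field satisfies
\begin{equation}\label{power}
\Box r^\ell\le-\ell\min(1,\ell-1)\,r^{\ell-2}\Gamma(\alpha)^2+2\ell\theta Ur^\ell.
\end{equation}

\begin{lemma}\label{lem:carl}
If $\alpha$ is admissible and $P'\le p\le P$, then
$$
\sup_t\|\alpha_t\|_p^p+\iint U|\alpha|^p\le C\|\alpha_0\|_p^p.
$$
\end{lemma}

\begin{proof}
The function $\Phi=r^p(1+b)^{1-p}$ is convex in $(r,b)$, and $\Box r\le2\theta Ur$ by \eqref{power}. Hence
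\begin{equation}\label{Phi}
\Box\Phi\le\Big(2p\theta U-\frac{p-1}{1+b}\,\Box b\Big)\Phi.
\end{equation}
Since $p-1\ge p/P$, \eqref{b} gives $\Box\Phi+|H|\Phi\le-\frac p{4P}U\Phi$. Now apply Lemma~\ref{lem:int}.
\end{proof}

\begin{lemma}\label{lem:bil}
If $\alpha$ and $\eta$ are admissible and $P'\le p\le P$, then
$$
\iint\big(\Gamma(\alpha)\Gamma(\eta)+U|\alpha||\eta|\big)\le C\|\alpha_0\|_p\|\eta_0\|_{p'}.
$$
\end{lemma}

\begin{proof}
The second term is bounded by H\"older's inequality and Lemma~\ref{lem:carl}. For the first we may assume by symmetry that $p\ge2$. Put $q=p'$, $\vartheta=1-2/p$, $r=|\alpha|$, $s=|\eta|$ and
$$
N=r^p+s^q,\qquad m=N^\vartheta,\qquad G=r^{p-2}\Gamma(\alpha)^2+s^{q-2}\Gamma(\eta)^2.
$$
By \eqref{power} and the Cauchy--Schwarz inequality,
$$
\Box N\le-cG+CUN,\qquad |dN|^2\le CNG.
$$
Using $r^2\le N^{1-\vartheta}$, we estimate the three terms of $\Box(mr^2)$:
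\begin{align*}
m\,\Box r^2&\le-2m\Gamma(\alpha)^2+CUN,\\
r^2\,\Box m&=r^2\big(\vartheta N^{\vartheta-1}\Box N+\vartheta(1-\vartheta)N^{\vartheta-2}|dN|^2\big)\le CUN+CG,\\
-2\ang{dm,dr^2}&\le4r\Gamma(\alpha)N^{\vartheta-1}|dN|\\
&\le m\Gamma(\alpha)^2+4r^2N^{\vartheta-2}|dN|^2\le m\Gamma(\alpha)^2+CG.
\end{align*}
For a large constant $\Lambda=\Lambda(P)$ it follows that
$$
\Box(\Lambda N+mr^2)\le-m\Gamma(\alpha)^2-s^{q-2}\Gamma(\eta)^2+CUN\le-2\Gamma(\alpha)\Gamma(\eta)+CUN,
$$
because $m\ge s^{q\vartheta}=s^{2-q}$. Lemmas~\ref{lem:int} and \ref{lem:carl} now give
$$
\iint\Gamma(\alpha)\Gamma(\eta)\le C\big(\|\alpha_0\|_p^p+\|\eta_0\|_q^q\big).
$$
The claim follows by homogeneity.
\end{proof}

These two lemmas use only $\Box b\ge U$, so they also hold on every interval $[t_0,1]$. The additional term $b/8t$ in \eqref{b} gives a Hardy inequality.

\begin{lemma}\label{lem:hardy}
Let $\tau>0$ and $\rho(t)=(t+\tau)^{-1/16}$. If $\alpha$ is admissible, then
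$$
\iint\rho\,U|\alpha|^2\le8\|\alpha_1\|_2^2+16\iint\rho\,\Gamma(\alpha)^2.
$$
\end{lemma}

\begin{proof}
Let $\Phi=r^2/(1+b)$ and $\Psi=r^2-\Phi=b\Phi$. By \eqref{Phi} with $p=2$ and \eqref{b},
$$
\Box\Phi\le\Big(4\theta-\frac14\Big)Ur^2-\frac\Psi{16t}.
$$
By \eqref{boch}, $\Box r^2\ge-2\Gamma(\alpha)^2-4\theta Ur^2$. Since $\rho'\ge-\rho/16t$, we obtain
$$
\Box(\rho\Psi)\ge-2\rho\,\Gamma(\alpha)^2+\Big(\frac14-8\theta\Big)\rho\,Ur^2.
$$
Apply Lemma~\ref{lem:int} to $-\rho\Psi$, and use $0\le\Psi\le r^2$, $\rho(1)\le1$ and $\frac14-8\theta-\kappa\ge\frac18$.
\end{proof}

\section{A vector-valued gradient estimate}\label{sec:grad}

\subsection{Two evolutions of a gradient}\label{sec:two}
Let $v\in\Sc$ be a function and let $\lambda\ge0$. Define a function $u$ and a $1$-form $Y$ by
$$
(\Box+\lambda^2)u=0,\quad u_0=v,\qquad\qquad(\Box+\lambda^2)Y=-EY,\quad Y_0=dv,
$$
and put
$$
\omega=du,\qquad z=d^*Y,\qquad\zeta=\omega-Y.
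$$
Since $d$ commutes with $\Box$,
\begin{equation}\label{zeta}
(\Box+\lambda^2)\omega=0,\qquad(\Box+\lambda^2)\zeta=EY,\qquad\zeta_0=0.
\end{equation}
Next let $\varphi\in C_c^\infty(\M)$ and differentiate the identity $\int\varphi z\,d\mu_t=\int\ang{d\varphi,Y}d\mu_t$. By \eqref{pair} we get $\partial_tz+Hz=d^*(\partial_tY+EY)$. Hence
\begin{equation}\label{z}
(\Box+\lambda^2)z=-Hz,\qquad z_0=\Delta_0v.
\end{equation}
The point is that no derivative of $\partial_tg_t$ appears in these equations.

The fields $u$, $z$, $\omega$ and $(\omega,Y)$ are admissible. So is $(\omega,Y,\kappa^{-1/2}\zeta)$, since for this field $|F|\le4\sqrt\kappa\,U|Y|\le\theta U|Y|$.

The pointwise bound $|d^*\alpha|\le\sqrt n|\nabla\alpha|$ would bring in the dimension. We avoid it by integrating by parts twice. For $1$-forms in $\Sc$, at each time,
\begin{equation}\label{div}
\begin{aligned}
\Big|\int d^*\alpha\,d^*\eta\,d\mu_t\Big|&=\Big|\int\big(\nabla_i\alpha_j\nabla^j\eta^i+\Ric(\alpha,\eta)\big)d\mu_t\Big|\\
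&\le\int\big(\Gamma(\alpha)\Gamma(\eta)+W|\alpha||\eta|\big)d\mu_t.
\end{aligned}
\end{equation}

\subsection{The estimate}
For a finite family $(f_k)$ we write $\|(f_k)\|_p$ for the $L^p$ norm of $(\sum|f_k|^2)^{1/2}$. The next result is an $R$-boundedness property of the kind studied in \cite{CO}.

\begin{proposition}\label{prop:grad}
There is $\kappa(P)>0$ such that the following holds if $\kappa\le\kappa(P)$ and $P'\le p\le P$. For all finite families of functions $v_k\in\Sc$ and numbers $\lambda_k\ge1$,
$$
\|(dv_k)\|_p\le C\big(\|(\lambda_kv_k)\|_p+\|(\lambda_k^{-1}\Delta_0v_k)\|_p\big),
$$
where all norms refer to $g_0$.
\end{proposition}

\begin{proof}
Let $u^k,\omega^k,Y^k,z^k,\zeta^k$ be associated with $v_k$ and $\lambda_k$ as in Section~\ref{sec:two}. Take compactly supported smooth $1$-forms $\eta_0^k$, extend them by $(\Box+\lambda_k^2)\eta^k=0$, and put
$$
J(t)=\sum_k\int\ang{\omega^k,\eta^k}\,d\mu_t.
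$$
We have $d\omega^k=0$ and $d^*\omega^k=z^k+d^*\zeta^k$. So \eqref{pair} gives
$$
-J'=\sum_k\int\Big(2\ang{dz^k,\eta^k}+2\lambda_k^2\ang{du^k,\eta^k}+2\,d^*\zeta^k\,d^*\eta^k-\ang{E\omega^k,\eta^k}\Big)d\mu_t.
$$
Consider the admissible fields
$$
\xi=(\lambda_ku^k,\lambda_k^{-1}z^k)_k,\qquad\alpha=(\omega^k,Y^k,\kappa^{-1/2}\zeta^k)_k,\qquad\eta=(\eta^k)_k.
$$
Since $\sum\lambda_k^2|\eta^k|^2\le\Gamma(\eta)^2$, the first two terms of $J'$ contribute at most $4\int\Gamma(\xi)\Gamma(\eta)\,d\mu_t$. Since $\lambda_k\ge1$, also $|J|\le\int\Gamma(\xi)\Gamma(\eta)\,d\mu_t$. By \eqref{div} and \eqref{b}, the last two terms of $J'$ contribute at most
$$
C\sqrt\kappa\int\big(\Gamma(\alpha)\Gamma(\eta)+U|\alpha||\eta|\big)d\mu_t.
$$
Now $J(0)=\int_0^1\big(J-(1-t)J'\big)dt$, so Lemma~\ref{lem:bil} gives
$$
|J(0)|\le C\big(\|\xi_0\|_p+\sqrt\kappa\,\|\alpha_0\|_p\big)\|\eta_0\|_{p'}.
$$
As $\zeta_0^k=0$, we have $\|\alpha_0\|_p=\sqrt2\,\|(dv_k)\|_p$. Taking the supremum over $\eta_0$ yields
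$$
\|(dv_k)\|_p\le C\|\xi_0\|_p+C\sqrt\kappa\,\|(dv_k)\|_p.
$$
The last term is finite, and is absorbed when $C\sqrt\kappa\le1/2$. By \eqref{z}, $\xi_0=(\lambda_kv_k,\lambda_k^{-1}\Delta_0v_k)_k$.
\end{proof}

\section{Almost orthogonality}\label{sec:orth}

From now on all evolutions have $\lambda=0$. We show that if $v$ has frequency about $s^{-1/2}$ for $\Delta_0$, then the energy of $dv$ is dissipated along the flow mainly at times comparable to $s$.

\begin{proposition}\label{prop:orth}
After decreasing $\kappa(P)$, the following holds if $\kappa\le\kappa(P)$. Let $v\in\Sc$, and let $\Box\omega=0$ with $\omega_0=dv$. Then for $0<\tau\le s\le1$,
\begin{align}
\int_0^\tau\!\!\int\big(\Gamma(\omega)^2+U|\omega|^2\big)d\mu_t\,dt&\le C\Big(\frac\tau s\Big)^{1/16}\big(\|dv\|_2^2+s\|\Delta_0v\|_2^2\big),\label{early}\\
\|\omega_1\|_2^2+\int_\tau^1\!\!\int\big(\Gamma(\omega)^2+U|\omega|^2\big)d\mu_t\,dt&\le C\tau^{-1}\|v\|_2^2.\label{late}
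\end{align}
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{sec:two}. Lemma~\ref{lem:bil} gives
$$
\int_0^1\|\omega_t\|_2^2\,dt=\iint\Gamma(u)^2\le C\|v\|_2^2.
$$
Hence $\|\omega_{t_0}\|_2^2\le C\tau^{-1}\|v\|_2^2$ for some $t_0<\tau$. Lemmas~\ref{lem:carl} and \ref{lem:bil} on $[t_0,1]$ now give \eqref{late}.

For \eqref{early} we restrict the family to $[0,s]$ and rescale, so that $s=1$. Let $\rho$ be as in Lemma~\ref{lem:hardy}, let $\alpha=(\omega,Y)$, and consider the finite quantities
$$
X=\iint\rho\,\Gamma(\alpha)^2,\qquad Z=\iint\rho\,U|\alpha|^2.
$$
By Lemmas~\ref{lem:hardy} and \ref{lem:carl},
\begin{equation}\label{ZX}
Z\le C\big(\|dv\|_2^2+X\big).
\end{equation}
To estimate $X$ we write $\Gamma(\alpha)^2=\Gamma(\zeta)^2+2\Gamma(\omega,Y)$. Since $\rho$ is decreasing, \eqref{boch} and \eqref{zeta} give
$$
\Box(\rho|\zeta|^2)\le-2\rho\,\Gamma(\zeta)^2+C\kappa\rho\,U|\alpha|^2.
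$$
As $\zeta_0=0$, Lemma~\ref{lem:int} shows that $\iint\rho\,\Gamma(\zeta)^2\le C\kappa Z$.

For the cross term we use $d\omega=0$ and the Bochner formula:
$$
\int\Gamma(\omega,Y)\,d\mu_t=\int\big(z\,d^*\omega+W\ang{\omega,Y}\big)d\mu_t,\qquad\|d^*\omega_t\|_2^2\le\int\Gamma(\omega)^2d\mu_t.
$$
By \eqref{z} and Lemma~\ref{lem:carl}, $\|z_t\|_2\le C\|\Delta_0v\|_2$. Also $\int_0^1\rho\,dt\le2$. Therefore
$$
2\iint\rho\,\Gamma(\omega,Y)\le\tfrac12X+C\|\Delta_0v\|_2^2+C\kappa Z.
$$
Altogether $X\le C\|\Delta_0v\|_2^2+C\kappa Z$. If $\kappa$ is small, this and \eqref{ZX} give
$$
X+Z\le C\big(\|dv\|_2^2+\|\Delta_0v\|_2^2\big).
$$
Since $\rho\ge(2\tau)^{-1/16}$ on $[0,\tau]$, \eqref{early} follows.
\end{proof}

\section{Boundedness of the Riesz transform}

\begin{theorem}\label{thm:contr}
For every $1<p<\infty$ there are $\kappa_p>0$ and $C_p$, depending only on $p$, such that \eqref{local} holds for every $\kappa_p$-controlled family on $[0,T]$.
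\end{theorem}

\begin{proof}
By scaling we take $T=1$. Let $P=2\max(p,p')$ and $\kappa_p=\kappa(P)$.

\emph{Decomposition of forms.} Let $\alpha,\eta\in\Sc$ be $1$-forms. Extend them by $\Box\alpha=\Box\eta=0$, and put $J(t)=\int\ang{\alpha,\eta}d\mu_t$. For $j\ge1$ let $I_j=[4^{-j},4^{1-j}]$. Define bilinear forms in the initial values by
$$
B_0(\alpha,\eta)=J(1),\qquad B_j(\alpha,\eta)=-\int_{I_j}J'\,dt\quad(j\ge1),\qquad B_j=0\quad(j<0).
$$
Then $\sum_jB_j(\alpha,\eta)=\int\ang{\alpha,\eta}d\mu_0$. By \eqref{pair} and the Bochner formula,
$$
|J'|\le C\int\big(\Gamma(\alpha)\Gamma(\eta)+U|\alpha||\eta|\big)d\mu_t.
$$
So Lemmas~\ref{lem:carl} and \ref{lem:bil} give
\begin{equation}\label{sumB}
\sum_j|B_j(\alpha,\eta)|\le C\|\alpha_0\|_\ell\|\eta_0\|_{\ell'},\qquad P'\le\ell\le P.
\end{equation}
Put $e_0(\alpha)=\|\alpha_1\|_2$ and $e_j(\alpha)^2=\int_{I_j}\int(\Gamma(\alpha)^2+U|\alpha|^2)\,d\mu_t\,dt$ for $j\ge1$. In the same way,
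\begin{equation}\label{Be}
|B_j(\alpha,\eta)|\le Ce_j(\alpha)e_j(\eta),\qquad\sum_{j\ge0}e_j(\eta)^2\le C\|\eta_0\|_2^2.
\end{equation}

\emph{Decomposition of functions.} Let $f\in C_c^\infty(\M)$ and $L=1+\Delta_0$. With $I_0=[1,\infty)$, the spectral theorem gives
$$
L^{-1/2}f=\sum_{k\ge0}v_k\ \text{ in }L^2,\qquad v_k=\frac2{\sqrt\pi}\int_{I_k}s^{1/2}Le^{-sL}f\,ds.
$$
For $s\ge1$, Proposition~\ref{prop:grad} applied to a single function and \eqref{stein} give $\|dLe^{-sL}f\|_p\le Ce^{-s}\|f\|_p$. Hence $\|dv_0\|_p\le C\|f\|_p$.

For $k\ge1$ we have $v_k\in\Sc$, and pointwise
$$
|2^kv_k|^2+|2^{-k}\Delta_0v_k|^2\le C\int_{I_k}\big(|sLe^{-sL}f|^2+|(sL)^2e^{-sL}f|^2\big)\frac{ds}s.
$$
Fix $N$, and let $k$ run from $1$ to $N$. Proposition~\ref{prop:grad} with $\lambda_k=2^k$ and \eqref{stein} give
\begin{equation}\label{dvk}
\|(dv_k)\|_\ell\le C\|f\|_\ell,\qquad\ell=P,\ P'.
\end{equation}
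Moreover the numbers $a_k=2^k\|v_k\|_2+2^{-k}\|\Delta_0v_k\|_2$ satisfy $\sum a_k^2\le C\|f\|_2^2$ and $\|dv_k\|_2\le a_k$.

\emph{Interpolation.} For a compactly supported smooth $1$-form $\eta$ and $m\in\mathbb Z$, put
$$
S_m(f,\eta)=\sum_{k=1}^NB_{k+m}(dv_k,\eta).
$$
Let $\epsilon_k$ be independent random signs. Then
$$
S_m(f,\eta)=\mathbb E\sum_k\epsilon_kB_{k+m}\Big(\sum_l\epsilon_l\,dv_l,\eta\Big).
$$
By \eqref{sumB}, the Khintchine--Kahane inequality and \eqref{dvk}, for $\ell=P,P'$,
\begin{equation}\label{Sp}
|S_m(f,\eta)|\le C\,\mathbb E\Big\|\sum_l\epsilon_l\,dv_l\Big\|_\ell\|\eta\|_{\ell'}\le C\|f\|_\ell\|\eta\|_{\ell'}.
\end{equation}
On the other hand,
$$
e_j(dv_k)\le C2^{-|j-k|/16}a_k.
$$
For $j>k$ this is \eqref{early} with $\tau=4^{1-j}$ and $s=4^{-k}$. For $0\le j\le k$ it follows from \eqref{late} with $\tau=4^{-j}$. So \eqref{Be} and the Cauchy--Schwarz inequality give
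\begin{equation}\label{S2}
|S_m(f,\eta)|\le C2^{-|m|/16}\|f\|_2\|\eta\|_2.
\end{equation}
Since $P'<p<P$, the Riesz--Thorin theorem applied to \eqref{Sp} and \eqref{S2} gives
$$
|S_m(f,\eta)|\le C2^{-c|m|}\|f\|_p\|\eta\|_{p'},
$$
where $c>0$ depends only on $p$. Summing over $m$, we obtain
$$
\Big|\int\Big(\sum_{k=1}^Nv_k\Big)d^*\eta\,d\mu_0\Big|=\Big|\sum_mS_m(f,\eta)\Big|\le C\|f\|_p\|\eta\|_{p'}.
$$
Let $N\to\infty$ and add the bound for $dv_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $\eps_p=\kappa_p^2/16$, which is less than $1/48$. Take $t_i\downarrow0$ and put $T_i=T-t_i$. By Shi's estimates \cite{Sh}, the flow $(g_{t_i+t})_{0\le t\le T_i}$ is regular. It satisfies \eqref{Rbound} with $T_i$ in place of $T$. Let $f$ and $\eta$ be smooth and compactly supported. By Lemma~\ref{lem:key} and Theorem~\ref{thm:contr},
\begin{equation}\label{approx}
\Big|\int(T_i^{-1}+\Delta_{t_i})^{-1/2}f\cdot d^*\eta\,d\mu_{t_i}\Big|\le C_p\|f\|_p\|\eta\|_{p'},
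\end{equation}
where $d^*$ and the norms refer to $g_{t_i}$.

Identify $L^2(\mu_{t_i})$ with $L^2(\mu_0)$ through multiplication by $(d\mu_{t_i}/d\mu_0)^{1/2}$. Since $g_{t_i}\to g_0$ smoothly on compact sets, $T_i^{-1}+\Delta_{t_i}$ converges to $T^{-1}+\Delta_0$ on $C_c^\infty(\M)$. By completeness this space is a core for all these operators. Hence they converge in the strong resolvent sense, and their inverse square roots converge strongly \cite[Theorems VIII.20 and VIII.25]{RS}. Passing to the limit in \eqref{approx} proves \eqref{local}.

Finally, $d(T^{-1}+\Delta_0)^{-1/2}f\to d\Delta_0^{-1/2}f$ in $L^2$ as $T\to\infty$. Fatou's lemma gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\alpha=\alpha(n,p)$ so that $|\Rm|\le\alpha/t$ implies $R\le\min(\eps_p,\eps_{p'})/t$, and take $\delta$ from Proposition~\ref{prop:exist}. By Theorem~\ref{thm:flow}, $\mathcal R=d\Delta^{-1/2}$ is bounded on $L^p$ and on $L^{p'}$, with bounds depending only on $p$. The remaining assertions follow from the identities $df=\mathcal R\Delta^{1/2}f$, $\Delta^{1/2}f=\mathcal R^*df$ and $d\Delta^{-1}d^*=\mathcal R\mathcal R^*$.
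\end{proof}

\section{Failure of doubling, and unboundedness for large $p$}\label{sec:ex}

In this section $n\ge4$ and $m=n-1$, and $g_S$ is the round metric on a unit sphere. The first example is a warped product of the type used in \cite{LNN} to make distances degenerate.

\begin{proposition}\label{prop:nondoub}
For every $\delta>0$ there is a complete metric of bounded curvature on $\R^n$ which has $R>0$, satisfies \eqref{iso}, and is not doubling.
\end{proposition}

\begin{proof}
Use coordinates $(y,x)\in\R^m\times\R$, with $r=|y|$. For small $a,\gamma>0$ let
$$
g=dr^2+f(r)^2g_S+\phi(r)^2dx^2,\qquad f=(1-a)r+a\arctan r,\qquad\phi=(1+r^2)^\gamma.
$$
This metric is smooth and complete, and has bounded curvature. The function $f$ is concave, $f\le r$, and $1-f'=ar^2/(1+r^2)$. Hence
\begin{align*}
R&=-2(m-1)\frac{f''}f+(m-1)(m-2)\frac{1-f'^2}{f^2}-2\frac{\phi''}\phi-2(m-1)\frac{f'\phi'}{f\phi}\\
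&\ge\frac{2a-C_m\gamma}{1+r^2},
\end{align*}
which is positive if $\gamma$ is small compared with $a$.

Since $(1-a)r\le f\le r$, it is enough to prove an almost Euclidean isoperimetric inequality for $dy^2+\phi^2dx^2$. We use Steiner's argument. By approximation, let $\Omega$ be a polyhedron with no face parallel to the $x$-axis. Let $\ell(y)$ be the Lebesgue measure of its slice over $y$, and put $D=\{\ell>0\}$ and $u=\phi\ell$. Over almost every point of $D$ the boundary consists of at least two graphs $x=w_i(y)$, and $\ell=\sum\pm w_i$. Therefore
\begin{align*}
\operatorname{Area}(\partial\Omega)=\int_D\sum_i\sqrt{1+\phi^2|dw_i|^2}\,dy&\ge\int_D\sqrt{4+\phi^2|d\ell|^2}\,dy\\
&\ge(1-\gamma)\int_D\sqrt{4+|du|^2}\,dy.
\end{align*}
The last step uses $|du-\phi\,d\ell|\le2\gamma u/r$ and Hardy's inequality $(m-1)\int u/r\,dy\le\int|du|\,dy$. The last integral is the Euclidean perimeter of $\{|x|<u(y)/2\}$. The Euclidean volume of this set is $\int u\,dy$, which is the volume of $\Omega$. So \eqref{iso} holds when $a$ and $\gamma$ are small.

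Finally let $z=(y,0)$ with $|y|=r$ large. The ball $B(z,r/2)$ lies in the set $\{r/2\le|y'|\le3r/2,\ |x|\le Cr^{1-2\gamma}\}$, so its volume is at most $Cr^n$. Moving along the axis $y'=0$, where $\phi=1$, we see that $B(z,4r)$ contains $\{|y'|\le r,\ |x|\le r\}$. Its volume is therefore at least $cr^{n+2\gamma}$, and \eqref{doub} fails.
\end{proof}

\begin{proposition}\label{prop:unbdd}
For every $\delta>0$ there is a complete metric on $\R^n$ which has $R\ge0$ and satisfies \eqref{iso}, and whose Riesz transform is unbounded on $L^p$ for all sufficiently large $p$.
\end{proposition}

\begin{proof}
Let $x$ be a coordinate function on the unit sphere $S^m$. As $m\ge3$, there is a smooth positive even function $\sigma$ of $x$, concentrated near $x=\pm1$, with $\int\sigma\,(1-(m-1)x^2)<0$. It is orthogonal to the first spherical harmonics, so $(\Delta-m)\psi=\sigma$ has a solution $\psi$ which is an even function of $x$. For $0\le\tau\le1$ and small $s>0$ put
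$$
\psi_\tau=\tau\psi-(1-\tau),\qquad h_\tau=e^{2s\psi_\tau}g_S.
$$
The scalar curvature of $h_\tau$ is
$$
R(h_\tau)=m(m-1)+2(m-1)s\big(\tau\sigma+(1-\tau)m\big)+O(s^2)>m(m-1).
$$
The function $x$ has mean zero for $h_1$. Using $|dx|^2=1-x^2$ and $\Delta x^2=2(m+1)x^2-2$ on the round sphere, we compute
\begin{align*}
\int\big(|dx|_{h_1}^2-mx^2\big)d\mu_{h_1}&=s\int\psi\,\big((m-2)(1-x^2)-m^2x^2\big)+O(s^2)\\
&=s\int\psi\,(\Delta-m)\big(1-(m-1)x^2\big)+O(s^2)<0.
\end{align*}
So the first nonzero eigenvalue $\lambda_1$ of $h_1$ is less than $m$.

Now consider $dr^2+r^2h_{\tau(r)}$, where $\tau(r)=0$ for $r\le1$ and $\tau(r)=1$ for large $r$. If $\tau$ varies slowly enough as a function of $\log r$, then $r^2R$ is as close as we like to $R(h_\tau)-m(m-1)$, so $R>0$. For $r\le1$ the metric is the round cone with warping function $e^{-s}r$. We round off its tip by using instead a concave smoothing of $\min(r-r_0,e^{-s}r)$ on $[r_0,1]$, where $r_0=(1-e^{-s})/2$. This keeps $R\ge0$. The resulting smooth metric on $\R^n$ is $(1+O(s))$-bi-Lipschitz to the Euclidean one, so it satisfies \eqref{iso} for small $s$.

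This manifold has one end, which is the cone over $h_1$, and $\nu=\sqrt{(n/2-1)^2+\lambda_1}$ is less than $n/2$. Guillarmou and Hassell \cite{GH} proved that on such a manifold the Riesz transform is unbounded on $L^p$ for $p>n/(n/2-\nu)$.
\end{proof}

\section{Generalisations}\label{sec:gen}

The scalar curvature may be negative if we ask only for the local Riesz transform.

\begin{theorem}\label{thm:loc}
Let $1<p<\infty$, let $\delta=\delta(n,p)$ be small enough, and let $(\M,g_0)$ be a complete $n$-manifold. Then $\|d(a+\Delta)^{-1/2}\|_{p\to p}\le C_p$ in each of the following cases.
\begin{enumerate}
\item $R\ge-k$ for some $k\ge0$, \eqref{iso} holds for domains contained in balls of radius $r_0$, and $a=C(n,p)(k+r_0^{-2})$.
\item The curvature is bounded, $R\ge-\delta$, \eqref{ent} holds for $0<\tau<2$, and $a=1$.
\item $g_0$ is the initial metric of a Ricci flow on $[0,T]$ with $|R|\le A$, and $a=\max(T^{-1},A/\eps_p)$.
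\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\alpha$ as in the proof of Theorem~\ref{thm:main}. In case (1), \cite[Theorem~1.4]{Cheng} gives a complete flow with $|\Rm|\le\alpha/t$ for a time $c(n,\alpha)\min(r_0^2,k^{-1})$. In case (2), \cite[Theorem~3.2]{LNN} gives such a flow on $[0,1]$. In both cases the lower bound on $R$ is preserved \cite[Corollary~2.3]{Chen}. So in all three cases \eqref{Rbound} holds on $[0,1/a]$, and Theorem~\ref{thm:flow} applies.
\end{proof}

\begin{remark}
Consider the normalised K\"ahler--Ricci flow on a compact K\"ahler manifold with semi-ample canonical bundle. It exists for all time, and its scalar curvature is bounded, by a theorem of Song and Tian \cite{ST}. Each time slice is thus the initial metric of an unnormalised flow as in case (3), with $T$ and $A$ independent of the slice. For every $p\in(1,\infty)$, the local Riesz transforms are therefore bounded on $L^p$ uniformly in time. This includes the flows which collapse.
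\end{remark}

\begin{remark}
Theorem~\ref{thm:contr} does not require the family to solve any equation. A constant family with $\Ric\ge0$ is $\kappa$-controlled for every $\kappa$, with $W=\beta=0$. So for regular metrics Theorem~\ref{thm:contr} contains Bakry's theorem, including its independence of the dimension.
\end{remark}

\begin{remark}
Let $\mathcal V$ be complete, with Ricci curvature bounded below and a Sobolev inequality of dimension $n>3$, and let $n'<p<n$. Carron \cite{Ca} showed that if the Riesz transform of $\mathcal V$ is bounded on $L^p$, then so is that of any connected sum of copies of $\mathcal V$. By Theorem~\ref{thm:main}, this applies to the manifolds of Proposition~\ref{prop:nondoub} with $\delta=\delta(n,n)$. We obtain boundedness for $p<n$ on connected sums in which, unlike those of \cite{HS}, the ends themselves are not doubling.
\end{remark}

\begin{remark}
We have not determined how fast $\eps_p$ and $\delta(n,p)$ must decay as $p\to\infty$. The dimension enters $\delta$ only through the pseudolocality theorem, and we do not know whether this dependence is necessary.
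\end{remark}

\end{document}
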